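\documentclass[12pt]{article}
\usepackage[UKenglish]{babel}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,microtype}
\usepackage[shortlabels]{enumitem}
\setlist{topsep=0.5ex,itemsep=0ex,parsep=0ex}
\usepackage[margin=28mm]{geometry}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\renewcommand{\baselinestretch}{1.1}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\emptyset}{\varnothing}
\newcommand{\defn}[1]{\emph{#1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\apex}{apex}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}
\title{\bf A Coarse Flat Wall Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

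\begin{document}
\maketitle

\begin{abstract}
The Flat Wall Theorem of Robertson and Seymour (1995) says that in a graph with no $H$ minor, every large wall has a large subwall that becomes flat once boundedly many vertices are deleted. We prove a coarse version, valid in all graphs and at all distances. If $G$ has no $d$-fat $H$ minor, then every large $O_H(d)$-fat grid in $G$ has a large part with the following property: after deleting boundedly many balls of radius $O_H(d)$, it attaches to the rest of $G$ only along its perimeter, and it has no cross whose two strands are at distance at least $d$. The number of balls is less than the apex number of $H$, which is optimal.

This property characterises the classes that exclude a fat minor. We also obtain a flat wall theorem for every non-planar excluded induced minor. When that induced minor is a string graph, such as $K_{t,t}$, the flat part is planar up to separations of order at most $3$.
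\end{abstract}

\section{Introduction}

Let $H$ be a non-planar graph. The Flat Wall Theorem of Robertson and Seymour~\cite{RS13} describes what a graph with no $H$ minor looks like around a large wall. After deleting a bounded number of vertices, some large subwall is separated from the rest of the graph by its perimeter, and the part so enclosed has no two disjoint paths joining opposite corners. This result is the point at which planarity enters both the Graph Minor Structure Theorem~\cite{RS16} and the algorithm for the disjoint paths problem. See \cite{Chuzhoy,GT,KTW} for other proofs and sharper bounds.

Coarse graph theory asks which parts of graph minor theory remain true when disjoint sets are required to be far apart. A \defn{$d$-fat model} of $H$ in a graph $G$ is a family $(M_\alpha\colon \alpha\in V(H)\cup E(H))$ of connected vertex sets such that $M_v\cap M_e\neq\emptyset$ whenever $v$ is an end of $e$, and all other pairs are at distance at least $d$. If there is such a model, then $H$ is a \defn{$d$-fat minor} of $G$. Georgakopoulos and Papasoglu~\cite{GP} conjectured that graphs with no $d$-fat $H$ minor are quasi-isometric to graphs with no $H$ minor, which would have carried the classical structure theory over to fat minors. This is false~\cite{DHIM}. Albrechtsen and Davies~\cite{AD} showed that such graphs need not be quasi-isometric to the members of any proper minor-closed class, and that the coarse Grid Minor Theorem fails. Even the weak coarse form of Menger's theorem fails~\cite{NSS}.

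Some consequences of the conjecture have since been established directly, including results on separators~\cite{BLPP} and asymptotic dimension~\cite{HIMW}. Gallai's theorem on $\A$-paths also has a coarse form. Hickingbotham and Joret~\cite{HJ} proved it at distance $2$, in the hope of contributing to a structure theorem for non-planar induced minors. Distel, Giocanti, Hodor, Legrand-Duchesne, and Micek~\cite{DGHLM} then proved a version for all distances.

This paper shows that the Flat Wall Theorem holds coarsely, with no assumption on the host graph. It is convenient to work with grids in place of walls. A \defn{square of order $n$} is a translate of $[n]^2$ in $\ZZ^2$, and $\|\cdot\|$ denotes the maximum norm. A \defn{$d$-fat grid of order $n$} in $G$ is a family $\B=(B_x\colon x\in S)$ of connected vertex sets, called \defn{cells}, indexed by a square $S$ of order $n$, such that:
\begin{itemize}
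\item $B_x\cup B_y$ is connected whenever $x-y\in\{(\pm1,0),(0,\pm1)\}$; and
\item $\dist_G(B_x,B_y)\geq d$ whenever $\|x-y\|\geq 2$.
\end{itemize}
Up to a constant factor in $n$, having such a grid is equivalent to having the $n\times n$ grid graph as a $d$-fat minor. For $A\subseteq S$, let $B(A):=\bigcup_{x\in A}B_x$. A grid $\CC=(C_x\colon x\in[r]^2)$ \defn{follows} $\B$ if some subsquare of $S$ can be cut into an $r\times r$ array of equal squares $Q_x$, called \defn{blocks}, so that $B(Q_x)\subseteq C_x$ for every $x$.

Let $Y\subseteq V(G)$. The grid $\CC$ is \defn{closed in $G-Y$} if its cells avoid $Y$ and, for every $x$ not on the perimeter of $[r]^2$, each neighbour of $C_x$ lies in $Y$ or in a cell $C_y$ with $\|x-y\|\leq1$. A \defn{$d$-cross} of $\CC$ is a pair of connected sets $P,P'\subseteq C([r]^2)$ with
\[
C_{(1,1)}\cup C_{(r,r)}\subseteq P,\qquad C_{(1,r)}\cup C_{(r,1)}\subseteq P',\qquad \dist_G(P,P')\geq d.
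\]
Finally, $\CC$ is \defn{$d$-flat in $G-Y$} if it is $d$-fat, is closed in $G-Y$, and has no $d$-cross. Distances are still measured in $G$. Let $\apex(H)$ be the least number of vertices whose deletion makes $H$ planar.

\begin{thm}\label{Main}
For every non-planar graph $H$ there exists $c\in\NN$ such that the following holds for all integers $d\geq1$ and $r\geq3$. Let $G$ be a graph and let $\B$ be a $cd$-fat grid of order at least $cr$ in $G$. Then $G$ contains one of the following:
\begin{enumerate}[(i)]
\item a $d$-fat model of $H$; or
\item a union $Y$ of at most $\apex(H)-1$ balls of radius at most $cd$, together with a grid of order $r$ that follows $\B$ and is $d$-flat in $G-Y$.
\end{enumerate}
\end{thm}

For $d=1$, flatness has its usual meaning. Indeed, suppose that a grid has no $1$-cross, take the subgraph induced by its cells, and contract the four corner cells. By the Two Paths Theorem (see \cite[Theorem~1.3]{KTW}), the resulting graph can be drawn in a disc with the corners on the boundary, after reductions along separations of order at most $3$.

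The number of balls in Theorem~\ref{Main} is $t-5$ when $H=K_t$. It matches the bound of Giannopoulou and Thilikos~\cite{GT} for ordinary minors, and is optimal for every $H$. To see this, take a large grid graph, add $\apex(H)-1$ vertices adjacent to all of it, and subdivide every edge many times. The resulting graph has no $H$ minor. If $r$ is large and an added vertex is not in $Y$, then closedness forces that vertex into two cells with distant indices, which is impossible. Each added vertex therefore needs its own ball.

The structure in Theorem~\ref{Main} is also sufficient for excluding a fat minor. So although such classes cannot be described by quasi-isometries to minor-free graphs, they can be described by flatness. The analogous statement for minors appears in~\cite{KTW}.

\begin{thm}\label{Char}
The following are equivalent for a class $\mathcal G$ of graphs:
\begin{enumerate}[(i)]
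\item for some graph $H$ and some $d\in\NN$, no graph in $\mathcal G$ has a $d$-fat $H$ minor;
\item there exist $a,d,D,n\in\NN$ such that, for every $G\in\mathcal G$ and every $D$-fat grid $\B$ of order $n$ in $G$, there is a union $Y$ of at most $a$ balls of radius at most $D$ and a grid of order $2a+19$ that follows $\B$ and is $d$-flat in $G-Y$.
\end{enumerate}
\end{thm}

We now turn to induced minors. Recall that $H$ is an \defn{induced minor} of $G$ if it arises from $G$ by vertex deletions and edge contractions. Every $2$-fat minor is an induced minor, so Theorem~\ref{Main} applies with $d=2$ to all $H$-induced-minor-free graphs. Here we can ask much less of the initial grid, and often obtain flatness in the classical sense. A \defn{string graph} is an intersection graph of curves in the plane.

\begin{thm}\label{Induced}
For every non-planar graph $H$ and every $s\in\NN$ there exists $c\in\NN$ such that the following holds for all $r\geq3$. Let $G$ be an $H$-induced-minor-free graph. Let $\B$ be a $2$-fat grid of order at least $cr$ in $G$ such that the closed neighbourhood of each vertex meets at most $s$ cells. Then there is a set $Y$, covered by $c$ balls of radius $c$, and a grid $\CC$ of order $r$ that follows $\B$ and is $2$-flat in $G-Y$. If $H$ is a string graph, then $\CC$ can be chosen to have no $1$-cross.
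\end{thm}

Every $3$-fat grid satisfies the hypothesis with $s=4$. If $G$ has no induced $K_{1,t}$, then every induced minor model of a grid graph satisfies it with $s=4t$. The last sentence of Theorem~\ref{Induced} covers $H=K_{t,t}$, and it fails for every $H$ that is not a string graph. Indeed, the strong product of a grid graph and $K_2$ is a string graph, and so excludes every such $H$ as an induced minor, but two disjoint paths can cross anywhere in it.

For graphs of bounded degree, the initial grid can be replaced by large treewidth. In particular, the coarse Grid Minor Theorem holds at every distance in bounded-degree classes that exclude an induced minor.

\begin{cor}\label{Degree}
For every non-planar graph $H$ and every $\Delta\in\NN$ there exists $k\in\NN$ such that the following holds for all $d\geq1$ and $r\geq3$. Let $G$ be an $H$-induced-minor-free graph with maximum degree at most $\Delta$ and sufficiently large treewidth. Then $G$ has a set $Y$ of at most $k$ vertices and a grid of order $r$ that is $2$-flat in $G-Y$. Moreover, $G$ has a $d$-fat grid of order $r$.
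\end{cor}

These results stop short of a full structure theorem. In particular, we do not decide whether $H$-induced-minor-free graphs are quasi-isometric to minor-free graphs. A natural next step is to decide whether a grid with no $2$-cross must be quasi-isometric to one with no $1$-cross. We have not tried to optimise $c$.

\medskip
\textbf{Note:} Filtser, Le, M\"ahlmann, Pilipczuk, and Pilipczuk~\cite{FLMPP} also prove a `flatness' theorem for fat minors. They use the word in the sense of sparsity theory, where it concerns scattered sets of vertices, and not in the sense of walls.

\section{Notation}

All graphs are finite. Let $\NN:=\{1,2,\dots\}$ and $[n]:=\{1,\dots,n\}$. A set $X\subseteq V(G)$ is \defn{connected} if it is non-empty and $G[X]$ is connected. We identify paths with their vertex sets. Let $N[X,\rho]$ be the set of vertices at distance at most $\rho$ from $X$ in $G$, and let $N[X]:=N[X,1]$. A \defn{ball} is a set $N[z,\rho]$ with $z\in V(G)$. Two sets are \defn{$d$-far} if their distance in $G$ is at least $d$. For $\A\subseteq V(G)$, an \defn{$\A$-path} is a path joining two distinct vertices of $\A$.

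Distances in the plane always refer to $\|\cdot\|$. A subset of $\ZZ^2$ is \defn{connected} if it is connected under horizontal and vertical unit steps. If $A$ is connected, then so is $B(A)$. Points of a square $S$ are \defn{$\ell$-dispersed in $S$} if they have distance at least $\ell$ from one another and from $\ZZ^2\setminus S$.

The \defn{rounding} of a set $A\subseteq\mathbb R^2$ is the set of points of $\ZZ^2$ within distance $\frac12$ of some point of $A$. The rounding of a compact connected set is connected. Sets at distance at least $3$ have roundings at distance at least $2$.

\section{Proof}

As in the classical proofs~\cite{Chuzhoy,KTW,RS13}, we first eliminate jumps between distant parts of the grid, and then eliminate crosses. The first step is the difficult one, since Menger's theorem is not available. We show that if jumps occur all over the grid, then either there is a fat model of $H$, or there is a \emph{spider}: a ball joined to the grid by many pairwise far paths. We delete a ball around the spider's centre and repeat at a much smaller scale. The change of scale ensures that a later spider's ball meets at most one leg of each earlier spider. A stable matching argument then shows that $\apex(H)$ spiders give a fat model of $H$, however their legs are entangled. So the process stops earlier, with a closed grid.

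We use the following coarse version of Gallai's theorem.

\begin{thm}[{\cite[Theorem~1]{DGHLM}}]\label{Gallai}
For all $k,\delta\in\NN$, every graph $G$ and $\A\subseteq V(G)$, either there are $k$ pairwise $\delta$-far $\A$-paths, or there is a set $Z$ of at most $4k-4$ vertices such that $N[Z,256^k\delta]$ meets every $\A$-path.
\end{thm}

We need the paths to stay close to a prescribed set, while remaining far apart in the whole graph.

\begin{lem}\label{Local}
Let $k,\delta\in\NN$, let $g:=256^{k+1}\delta$, and let $\A\subseteq X\subseteq V(G)$. Then either $N[X,g]$ contains $k$ pairwise $\delta$-far $\A$-paths, or there is a set $Z$ of at most $4k$ vertices such that $N[Z,g]$ meets every $\A$-path in $G[X]$.
\end{lem}

\begin{proof}
Form $G'$ by identifying the vertices outside $N[X,g]$, if there are any, into one vertex $\omega$. This does not increase distances, and $\dist_{G'}(\omega,X)>g$. Apply Theorem~\ref{Gallai} to $G'$ with $k+1$ in place of $k$. If it gives $k+1$ paths, then $k$ of them avoid $\omega$ and are as required. If it gives a set $Z$, then $Z\setminus\{\omega\}$ is as required, because every path of $G'$ with length at most $g$ and an end in $X$ avoids $\omega$.
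\end{proof}

The next lemma routes a planar graph through dispersed points. Results of this kind go back to Robertson and Seymour~\cite{RS7}. We give a short proof of the form that we need.

\begin{lem}\label{Routing}
For every planar graph $\Gamma$ and every $p\in\NN$ there exists an integer $L\geq2$ with the following property. Let $\lambda\geq3$ and $q\in[p]$, let $x_1,\dots,x_q$ be $L\lambda$-dispersed in a square $S$, and let $v_1,\dots,v_q\in V(\Gamma)$, with repetitions allowed. Then there are connected sets $A_\alpha\subseteq S$, for $\alpha\in V(\Gamma)\cup E(\Gamma)$, such that:
\begin{enumerate}[label=\textup{(R\arabic*)}]
\item $A_v\cap A_e\neq\emptyset$ whenever $v$ is an end of $e$, and all other pairs have distance at least $2$; and
\item\label{R2} $A_{v_i}$ contains every point of $S$ within distance $\lambda$ of $x_i$, and every other $A_\alpha$ has distance at least $2$ from $x_i$.
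\end{enumerate}
\end{lem}

\begin{proof}
We may fix $q$ and $v_1,\dots,v_q$, as there are finitely many choices. A \defn{configuration} is an axis-parallel rectangle in $\mathbb R^2$ with points $x_1,\dots,x_q$ in it that have distance at least $1$ from one another and from its boundary. For $0<\varepsilon<1$, an \defn{$\varepsilon$-solution} is a family of compact connected sets $A_\alpha$ in the interior of the rectangle such that incident pairs meet, all other pairs have distance at least $\varepsilon$, and the $\varepsilon$-ball around each $x_i$ lies in $A_{v_i}$ and misses every other $A_\alpha$.

Each configuration has an $\varepsilon$-solution for some $\varepsilon$. Indeed, draw $\Gamma$ in the plane with vertices as disjoint discs and edges as disjoint arcs between their boundaries. Choose $q$ distinct points, the $i$-th in the interior of the disc of $v_i$. Now apply a homeomorphism from the plane to the open rectangle that takes these points to $x_1,\dots,x_q$.

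An $\varepsilon$-solution is an $\frac\varepsilon2$-solution for all sufficiently close configurations. Up to translation, the configurations whose side lengths are at most $q+1$ form a compact set. Hence one value of $\varepsilon$ works for all of them. The same value works for an arbitrary configuration. To see this, note that on each axis the coordinates of the points cut the side of the rectangle into at most $q+1$ intervals. Shrink each interval of length greater than $1$ linearly to length $1$. The result is a configuration with side lengths at most $q+1$. The shrinking map is a homeomorphism that does not increase distances, so the preimage of an $\varepsilon$-solution is an $\varepsilon$-solution.

Let $L:=\lceil2/\varepsilon\rceil$. Take the rectangle formed by the unit squares centred at the points of $S$, and use $L\lambda/2$ as the unit of length. The given points then form a configuration, and $\varepsilon$ units amount to at least $\lambda$. The roundings of the sets in an $\varepsilon$-solution are as required.
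\end{proof}

The following lemma is the heart of the proof.

\begin{lem}\label{Closed}
For every non-planar graph $H$ there exists $c_0\in\NN$ such that the following holds for all $d,r\in\NN$. Let $G$ be a graph with no $d$-fat $H$ minor, and let $\B$ be a $c_0d$-fat grid of order at least $c_0r$ in $G$. Then there is a union $Y$ of at most $\apex(H)-1$ balls of radius at most $c_0d$, and a $2d$-fat grid of order $r$ that follows $\B$ and is closed in $G-Y$.
\end{lem}

\begin{proof}
Let $a:=\apex(H)$, and choose $U=\{u_1,\dots,u_a\}\subseteq V(H)$ with $H-U$ planar. A $d$-fat model of a subdivision of $H$ yields one of $H$. So, after subdividing the edges inside $U$, we may assume that $U$ is independent. Let $m:=|E(H)|$. Let $L$ satisfy Lemma~\ref{Routing} with $p=2m$, both for $H-U$ and for the edgeless graph on $V(H)$. Set $\ell:=3L$. In this proof, \emph{dispersed} means $\ell$-dispersed. Write $D:=c_0d$. The constant $c_0$, and a constant $n_0$, will be fixed after Claim~\ref{Spider}.

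Choose squares $R_1,\dots,R_{n_0}$ of order $\ell r$, called \defn{boxes}, in order along the main diagonal of the index square of $\B$. Leave gaps of $10\ell$ between their projections to the first axis, and a margin of $10\ell$ at both ends. For non-empty $I\subseteq[n_0]$, let $S(I)$ be the smallest square containing all points within distance $2\ell$ of the boxes $R_i$ with $i\in I$. We will use the following fact when $|I|\geq4$.
\begin{itemize}
\item[$(*)$] For every $w\in\ZZ^2$ there exists $I'\subseteq I$ with $|I'|\geq(|I|-3)/2$ such that $S(I')$ has distance more than $2\ell$ from $w$ and from $\ZZ^2\setminus S(I)$.
\end{itemize}
To obtain $I'$, discard the first and last boxes, and the box (if any) whose projection is within distance $4\ell$ of the projection of $w$. Of the remaining boxes, keep those to the left of $w$ or those to the right of $w$, whichever are more numerous.

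For a square $S$ and $F\subseteq S$, say that $J\subseteq V(G)$ is \defn{$t$-clear of $S$ except at $F$} if $J$ is $t$-far from $B_y$ for every $y\in S$ at distance at least $2$ from $F$. A \defn{handle on $S$} with \defn{feet} $x,y\in S$ is a connected set that meets $B_x$ and $B_y$ and is $d$-clear of $S$ except at $\{x,y\}$.

\begin{claim}\label{Handles}
No square $S$ has $m$ pairwise $d$-far handles whose $2m$ feet are dispersed in $S$.
\end{claim}

\begin{proof}
Otherwise, assign a different handle $M_e$ to each edge $e=vv'$ of $H$, and assign its two feet to $v$ and $v'$. Apply Lemma~\ref{Routing} with $\lambda=3$ to the edgeless graph on $V(H)$, and let $M_v:=B(A_v)$. This is a $d$-fat model of $H$.
\end{proof}

Let $i\in I$. A \defn{$\rho$-jump from $R_i$ on $S(I)$} is a path $J$ such that:
\begin{enumerate}[label=(J\arabic*)]
\item\label{J1} $J$ starts in $B_x$ and ends in $B_y$, where $x\in R_i$, $y\in S(I)$, and $\|x-y\|\geq\ell$; and
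\item\label{J2} each vertex of $J$ has distance more than $\rho$ from $B(S(I))$, or distance at most $3\rho$ from an end of $J$.
\end{enumerate}
A \defn{$(\delta,\rho)$-spider on $I$} consists of a vertex $z$, the \defn{centre}, the ball $N[z,5\rho]$, the \defn{body}, and paths $(P_i\colon i\in I)$, the \defn{legs}, such that:
\begin{enumerate}[label=(S\arabic*)]
\item $P_i$ starts in $B_{x_i}$ for some $x_i\in R_i$, its \defn{foot}, and ends in the body;
\item the legs are pairwise $\delta$-far; and
\item\label{S3} $P_i$ is $2d$-clear of $S(I)$ except at $\{x_i\}$.
\end{enumerate}
A spider on $I$ restricts to a spider on any non-empty subset of $I$.

\begin{claim}\label{Spider}
For every $n\in\NN$ there are $f(n),\gamma(n)\in\NN$, depending only on $n$ and $H$, with the following property. Let $\delta\geq4d$ and $\rho:=\gamma(n)\delta$, and suppose that $D\geq100\rho$. Let $|I|\geq f(n)$, and for each $i\in I$ let $J_i$ be a $\rho$-jump from $R_i$ on $S(I)$. Then there is a $(\delta,\rho)$-spider on an $n$-element subset of $I$ whose body and legs lie within distance $11\rho$ of $B(S(I))\cup\bigcup_{i\in I}J_i$.
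\end{claim}

\begin{proof}
Set
\[
k:=2nm,\qquad h:=k(4n+1),\qquad f(n):=h(4h+5)+2h+2,\qquad \gamma(n):=4\cdot256^{k+1}.
\]
Thus $\rho=4g$, where $g$ is as in Lemma~\ref{Local}. Let $x_i,y_i$ be the points given by \ref{J1} for $J_i$.

We first find a set $I_1\subseteq I$ of size $h$, a square $S\supseteq S(I_1)$, a set $F\supseteq\{x_i\colon i\in I_1\}$ that is dispersed in $S$, a set $X\subseteq B(S(I))\cup\bigcup_iJ_i$, and vertices $b_x\in B_x\cap X$ for $x\in F$, such that:
\begin{enumerate}[label=(X\arabic*)]
\item\label{X1} for each $i\in I_1$, some path in $G[X]$ joins $b_{x_i}$ to a vertex $b_x$ with $x\neq x_i$; and
\item\label{X2} each vertex of $X$ has distance more than $\rho$ from $B(S)$, or distance at most $3\rho$ from some $b_x$.
\end{enumerate}
A \defn{zone} is either the set of points of $S(I)$ at distance less than $\ell$ from $\ZZ^2\setminus S(I)$, or the set of points of $S(I)$ at distance less than $\ell$ from one point $w\in S(I)$. Zones are connected.

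Suppose that some zone $E$ contains $y_i$ for at least $2h+3$ indices $i$. Applying $(*)$ to these indices gives $h$ of them, forming a set $I_1$, such that $S:=S(I_1)$ has distance at least $2$ from $E$. Let $F:=\{x_i\colon i\in I_1\}$, let $b_{x_i}$ be the first vertex of $J_i$, and let $X:=B(E)\cup\bigcup_{i\in I_1}J_i$. Then $X$ is connected, which gives \ref{X1}. Since $B(E)$ is $D$-far from $B(S)$, \ref{X2} follows from \ref{J2}.

Now suppose that there is no such zone. Discard the at most $2h+2$ indices $i$ for which $y_i$ lies in the zone along the perimeter. For each remaining $i$, there are at most $2h+2$ other indices $j$ such that $x_j$ or $y_j$ has distance less than $\ell$ from $y_i$. A digraph with maximum out-degree $q$ is $(2q+1)$-colourable. So there is a set $I_1$ of $h$ indices such that the points $x_i,y_i$ with $i\in I_1$ are dispersed in $S:=S(I)$. Let $F$ consist of these points, let $b_{x_i}$ and $b_{y_i}$ be the ends of $J_i$, and let $X:=\bigcup_{i\in I_1}J_i$. Again \ref{X1} and \ref{X2} hold.

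In both cases the vertices $b_x$ are pairwise $D$-far. Apply Lemma~\ref{Local} to the set $N[X,\delta]$ with $\A:=\{b_{x_i}\colon i\in I_1\}$.
\begin{itemize}
\item If it gives $k$ paths, orient them arbitrarily and let $Z:=\emptyset$.
\item If it gives a set $Z$, discard the at most $4k$ vertices of $\A$ in $N[Z,5\rho]$. From each other vertex of $\A$, take a path given by \ref{X1}.
\end{itemize}
These paths have distinct first vertices. Stop each path as soon as it comes within distance $5\rho$ of a vertex of $Z$, or of a vertex $b_x$ other than its first vertex. Choose such a vertex as its \defn{target}, and call the shortened path a \defn{strand}.

The strands are pairwise $\delta$-far. This is clear in the first case. In the second case, two strands at distance less than $\delta$ would give an $\A$-path in $N[X,\delta]$ that avoids $N[Z,g]$.

Every vertex of a strand lies within distance $g+\delta\leq\rho/2$ of $X$. By \ref{X2}, it has distance more than $\rho/2$ from $B(S)$, or distance at most $4\rho$ from some $b_x$. In the latter case $b_x$ is the first vertex of the strand, by the stopping rule. Hence the strand starting at $b_{x_i}$ is $2d$-clear of $S$ except at $\{x_i\}$. If $n$ strands have the same target, then they are the legs of the required spider, with that target as its centre.

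So suppose that every target belongs to fewer than $n$ strands. Then at least $k$ strands have a target of the form $b_x$; in the second case above this is because $h-4k-4k(n-1)=k$. Regard each such strand as an arc from its first vertex to its target. An arc shares an end with fewer than $2n$ arcs, so we can choose $m$ of them with all $2m$ ends distinct. Extend each chosen strand to its target by a shortest path, which has length $5\rho$. This gives $m$ handles on $S$ with dispersed feet.

The added paths are pairwise $d$-far, as $D\geq100\rho$. Suppose that a vertex $v$ of the path added to a strand $P$ has distance less than $d$ from another chosen strand $P'$. Since $P'$ has distance at least $5\rho$ from the target of $P$, the vertex $v$ has distance less than $d$ from the end of $P$. Then $\dist_G(P,P')<2d$, which is false. So the handles are pairwise $d$-far, contrary to Claim~\ref{Handles}.
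\end{proof}

We now fix the constants. Let $n_a$ be large enough, in terms of $a$ and $m$, for the application of Ramsey's theorem below, and let $\delta_a:=4d$. For $s=a,a-1,\dots,1$, set
\[
n_{s-1}:=f(2n_s+3),\qquad \rho_s:=\gamma(2n_s+3)\,\delta_s,\qquad \delta_{s-1}:=20\rho_s.
\]
Let $\beta:=20\rho_1$. Both $n_0$ and $\beta/d$ depend only on $H$. So we may choose $c_0$, depending only on $H$, such that the boxes fit and $D\geq10\beta$.

Starting from $I_0:=[n_0]$ and $Z_0:=\emptyset$, we try to construct sets $I_0\supseteq I_1\supseteq\dots\supseteq I_a$ with $|I_s|\geq n_s$ and, for each $s\in[a]$, a $(\delta_s,\rho_s)$-spider on $I_s$ with centre $z_s$. Writing $Z_s:=\{z_1,\dots,z_s\}$, we require that:
\begin{enumerate}[label=(Z\arabic*)]
\item\label{Z1} $\dist_G(Z_s,B(S(I_s)))>2\beta$; and
\item\label{Z2} the body and legs of the $s$-th spider have distance more than $9\rho_1$ from $Z_{s-1}$.
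\end{enumerate}
Suppose that $s-1$ steps are complete, and that for every $i\in I_{s-1}$ there is a $\rho_s$-jump from $R_i$ on $S(I_{s-1})$ avoiding $N[Z_{s-1},\beta]$. Claim~\ref{Spider} gives a spider on $2n_s+3$ indices. It satisfies \ref{Z2}, by \ref{Z1} for $s-1$ and since $\beta-11\rho_s\geq9\rho_1$. As $D>4\beta$, the indices of the cells meeting $N[z_s,2\beta]$ are pairwise within distance $1$. So $(*)$ gives a set $I_s$ satisfying \ref{Z1}, and step $s$ is complete.

\begin{claim}\label{Stops}
It is not possible to complete all $a$ steps.
\end{claim}

\begin{proof}
Suppose otherwise. Restrict all the spiders to $I_a$, and let $S:=S(I_a)$. If $s<t$, then $N[z_t,5\rho_t+d]$ meets at most one leg of the $s$-th spider, since $10\rho_t+2d<\delta_s$. Discard the at most $a^2$ indices of such legs. By \ref{Z1} and \ref{Z2}, each body is now $d$-far from $B(S)$ and from the bodies and legs of the other spiders.

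Split the remaining indices into $a$ almost equal parts, and for the $s$-th spider keep only the legs indexed by the $s$-th part. By repeated use of the bipartite Ramsey theorem, we can keep $m$ legs of each spider so that, for any two spiders, either each leg of one is $d$-far from each leg of the other, or no leg of one is $d$-far from any leg of the other. The feet of these $am$ legs lie in distinct boxes, so they are dispersed in $S$.

Suppose that the first alternative always holds. Assign to each edge $e=u_sv$ of $H$ its own leg $M_e$ of the $s$-th spider, and assign the foot of this leg to $v$. Apply Lemma~\ref{Routing} to $H-U$ with $\lambda=3$. Let $M_\alpha:=B(A_\alpha)$ for each vertex or edge $\alpha$ of $H-U$, and let $M_{u_s}$ be the body of the $s$-th spider. By \ref{R2} and \ref{S3}, this is a $d$-fat model of $H$, a contradiction.

So two spiders have legs $P_1,\dots,P_m$ and $P'_1,\dots,P'_m$ with $\dist_G(P_i,P'_j)<d$ for all $i,j$. We splice these legs using a stable matching, as in Fleiner's proof~\cite{Fleiner} of Pym's linkage theorem. Form a bipartite multigraph on the legs, with an edge between $P_i$ and $P'_j$ for each pair $(p,p')\in P_i\times P'_j$ such that $\dist_G(p,p')<d$. Each leg prefers edges whose vertex on that leg comes earlier, with ties broken arbitrarily. The Gale--Shapley theorem~\cite{GS}, which holds for multigraphs, gives a matching such that every other edge has an end that is matched and prefers its matching edge. This matching is perfect, since every $P_i$ is joined to every $P'_j$.

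For each matching edge $(p,p')$, take the initial segments of its two legs up to $p$ and $p'$, and join them by a shortest path from $p$ to $p'$. By \ref{S3}, the result is a handle on $S$. The legs of one spider are pairwise $4d$-far, and every vertex of a joining path is within distance $d$ of both its legs. So each joining path is $d$-far from all other legs and all other joining paths.

It remains to compare initial segments from different handles and different spiders. Suppose that they contain vertices $q\in P_i$ and $q'\in P'_j$ with $\dist_G(q,q')<d$. By the previous paragraph, neither $q$ nor $q'$ is the last vertex of its segment. Hence both $P_i$ and $P'_j$ prefer $(q,q')$ to their matching edges, which is impossible. Thus the $m$ handles are pairwise $d$-far, contrary to Claim~\ref{Handles}.
\end{proof}

By Claim~\ref{Stops}, some step $s\leq a$ cannot be carried out. Let $S:=S(I_{s-1})$, $Z:=Z_{s-1}$, and $\rho:=\rho_s$. Then $|Z|\leq a-1$, and there is a box $R=R_i$ with $i\in I_{s-1}$ such that every $\rho$-jump from $R$ on $S$ meets $N[Z,\beta]$. Let
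\[
Y:=N[Z,\beta+2d]\qquad\text{and}\qquad W:=N[B(S),2\rho].
\]
These sets are disjoint by \ref{Z1}. Cut $R$ into blocks $(Q_x\colon x\in[r]^2)$ of order $\ell$. Let $C_x$ be the union of $N[B(Q_x),2\rho]$ and all components of $G-Y-W$ with a neighbour in $N[B(Q_x),2\rho]$. Each $C_x$ is connected, contains $B(Q_x)$, and avoids $Y$. The next claim therefore finishes the proof.

\begin{claim}
The family $(C_x\colon x\in[r]^2)$ is a $2d$-fat grid that is closed in $G-Y$.
\end{claim}

\begin{proof}
Say that a vertex $v$ is \defn{anchored} at $y\in S$ if there is a path in $G-Y$ from some $b\in B_y$ to $v$ whose vertices all lie in $N[b,2\rho]$ or outside $W$. Every vertex of $N[B_y,2\rho]$ is anchored at $y$, and every vertex of $C_x$ is anchored at some point of $Q_x$.

Suppose that $v$ is anchored at $y\in R$, that $v'$ is anchored at $y'\in S$, and that $\dist_G(v,v')<2d$. Join the two anchoring paths by a shortest path from $v$ to $v'$. The union avoids $N[Z,\beta]$. It contains a path between the first vertices of the anchoring paths, and this path satisfies \ref{J2} since $2d\leq\rho$. It is not a $\rho$-jump, so $\|y-y'\|<\ell$.

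It follows that $C_x$ and $C_{x'}$ are $2d$-far whenever $\|x-x'\|\geq2$. Now suppose that $x$ is not on the perimeter, and let $v'\notin Y$ be a neighbour of $C_x$. If $v'\notin W$, then $v'\in C_x$ by definition. Otherwise $v'\in N[B_{y'},2\rho]$ for some $y'\in S$, and $y'$ has distance less than $\ell$ from $Q_x$. So $y'\in Q_{x'}$ for some $x'$ with $\|x-x'\|\leq1$, and $v'\in C_{x'}$.
\end{proof}
\end{proof}

We next eliminate crosses. Given a grid $\CC$ and a subsquare $R$ of order $2r$, let $\CC_R$ be the grid of order $r$ obtained by cutting $R$ into blocks of order $2$ and merging the cells of each block. If $\CC$ is $d$-fat, is closed in $G-Y$, or follows $\B$, then $\CC_R$ has the same property.

\begin{lem}\label{Crosses}
For every graph $H$ there exists $c_1\in\NN$ such that the following hold for all $r\geq3$ and every $d$-fat grid $\CC$ of order at least $c_1r$ in a graph $G$:
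\begin{enumerate}[(i)]
\item if every $\CC_R$ of order $r$ has a $d$-cross, then $H$ is a $d$-fat minor of $G$;
\item if $d\geq2$, $H$ is a string graph, and every $\CC_R$ of order $r$ has a $1$-cross, then $H$ is an induced minor of $G$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), fix a drawing of $H$ with vertices as disjoint discs and edges as simple polygonal arcs between their boundaries. We may assume that each arc meets only the discs of its ends, and that arcs meet only in finitely many crossings, each involving two arcs. We may also assume that the crossings have rational coordinates, and that near each crossing the two arcs are straight with slopes $1$ and $-1$.

Scale the drawing by $\kappa r$, where $\kappa=\kappa(H)$ is a large multiple of the denominators, and translate it so that the crossings lie in $(\frac12,\frac12)+\ZZ^2$. For suitable $c_1$, the drawing fits inside the index square of $\CC$. Each crossing is the centre of a square $R$ of order $2r$. As $\kappa$ is large, these squares are pairwise at distance at least $3$, and within distance $3$ of $R$ the drawing consists of the two straight segments. Moreover, outside these squares, non-incident parts of the drawing have distance at least $3$.

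For $\alpha\in V(H)\cup E(H)$, let $A_\alpha$ be the rounding of the disc or arc of $\alpha$, with the points of all the squares $R$ removed. For each $R$ choose a $d$-cross of $\CC_R$, and give each of its two sets to the edge that runs through the corresponding corners. Let $M_\alpha$ be the union of $C(A_\alpha)$ and the sets given to $\alpha$. Each $M_\alpha$ is connected, and incident pairs meet.

Consider the crossing of edges $e$ and $e'$ in $R$. The set given to $e'$ is disjoint from the set given to $e$. So it is covered by the cells indexed by points of $R$ outside the two corner blocks used by $e$. These points have distance at least $2$ from $A_e$. Hence the set given to $e'$ is $d$-far from $C(A_e)$. The remaining distance conditions follow from the definition of a $d$-cross and the fatness of $\CC$. Thus $(M_\alpha)$ is a $d$-fat model of $H$.

For (ii), represent $H$ by simple polygonal arcs, one for each vertex, that meet only in crossings as above. Repeat the construction with $1$-crosses. Whenever the two sets of a cross are not adjacent, extend one of them along a shortest path in $C(R)$ towards the other until they are adjacent. The resulting sets $(M_v\colon v\in V(H))$ are connected and pairwise disjoint. Two of them are adjacent if their arcs cross, and are $2$-far otherwise. Hence $H$ is an induced minor of $G$.
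\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
Let $c:=c_0c_1$, and suppose that $G$ has no $d$-fat $H$ minor. Lemma~\ref{Closed} gives $Y$ and a $d$-fat grid $\CC$ of order $c_1r$ that follows $\B$ and is closed in $G-Y$. By Lemma~\ref{Crosses}(i), some $\CC_R$ of order $r$ has no $d$-cross, and this grid is $d$-flat in $G-Y$.
\end{proof}

\section{Consequences}

\begin{proof}[Proof of Theorem~\ref{Char}]
In (i) we may assume that $H$ is non-planar, and then (ii) follows from Theorem~\ref{Main}.

Now assume (ii). We show that no $G\in\mathcal G$ has a $(3D+d)$-fat model $(M_\alpha)$ of the complete graph on $[n]^2$. Suppose that there is one. Let $B_x$ be the union of $M_x$ and the sets of the edges from $x$ to $x+(1,0)$ and $x+(0,1)$, where these exist. This defines a $D$-fat grid $\B$ of order $n$. Take $Y$ and a flat grid $\CC$ from (ii). Index its cells $C_z$ and blocks $Q_z$ by $\{-r,\dots,r\}^2$, where $r:=a+9$.

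Choose $p\in Q_{(0,0)}$, and choose one point in each of $Q_{(r,0)},\dots,Q_{(r,a)}$. A ball of radius $D$ meets $M_e$ for at most one edge $e$. So one of these $a+1$ points, say $q$, satisfies $M_{pq}\cap Y=\emptyset$. Follow a path in $M_{pq}$ from $M_p$ to $M_q$. Since $\CC$ is closed in $G-Y$, an initial segment $J$ of this path lies in the cells $C_z$ with $\|z\|\leq r-2$, and joins $C_{(0,0)}$ to a cell $C_w$ with $\|w\|=r-2$.

Reflect the coordinates so that $w_1,w_2\geq0$, and write $\sigma(z):=z_1+z_2$. Then $\sigma(w)\geq7$, and the index $z$ of the block containing $q$ satisfies $|\sigma(z)|\geq9$. Let
\begin{align*}
A&:=\{z\colon \sigma(z)\geq7\}\cup\{z\colon z_1,z_2\leq0\text{ and }|z_1-z_2|\leq1\},\\
A'&:=\{z\colon \sigma(z)\in\{3,4\}\}\cup\{z\colon \|z\|=r\text{ and }0\leq\sigma(z)\leq4\}.
\end{align*}
These sets have distance at least $2$, so $C(A)$ and $C(A')$ are $d$-far. Define
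\[
P:=J\cup C(A)\qquad\text{and}\qquad P':=C_{(r,-r)}\cup C_{(-r,r)}\cup\bigcup_{z\in A'}B(Q_z).
\]
Both sets are connected, $P$ contains $C_{(r,r)}\cup C_{(-r,-r)}$, and $P'\subseteq C(A')$. The path $J$ is $d$-far from the corner cells because $\CC$ is $d$-fat. It is $d$-far from $B(Q_z)$ for each $z\in A'$ because $p,q\notin Q_z$ and the model is $d$-fat. So $P$ and $P'$ form a $d$-cross, a contradiction.
\end{proof}

For Theorem~\ref{Induced}, we first make the given grid fat by deleting a few neighbourhoods.

\begin{lem}\label{Fatten}
For every non-planar graph $H$ and all $s,D\in\NN$ there exists $c_2\in\NN$ such that the following holds for all $r\in\NN$. Let $G$ be a graph with no $2$-fat $H$ minor. Let $\B$ be a $2$-fat grid of order at least $c_2r$ in $G$ such that each closed neighbourhood meets at most $s$ cells. Then there is a set $Z$ of at most $c_2$ vertices, and a grid of order $r$ that follows $\B$ and is $D$-fat as a grid of the graph $G-N[Z]$.
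\end{lem}

\begin{proof}
Let $m:=|E(H)|$, $q:=sD$, and $k:=(2q+1)m$. Let $L$ be given by Lemma~\ref{Routing} for $p=mq$ and the edgeless graph on $V(H)\cup\{*\}$, where $*$ is a new vertex. Set $\Lambda:=3(L+1)^{mq}$ and $b:=2\Lambda+1$. Let $S_0$ be the index square of $\B$. For large $c_2$, there are $qk+1$ squares of order $br$ in $S_0$, again called boxes, that have distance more than $2b$ from one another and more than $(mq+1)L\Lambda$ from $\ZZ^2\setminus S_0$.

A \defn{shortcut} for a box $R$ is a path $J$ with at most $D$ vertices that joins $B_x$ to $B_y$, where $x,y\in R$ and $\|x-y\|\geq b$. The points $x,y$ are its \defn{feet}. Its \defn{trace} is the set of $z\in S_0$ with $B_z\cap N[J]\neq\emptyset$, and has size at most $q$.

We greedily choose pairwise $2$-far shortcuts for distinct boxes. Suppose that fewer than $k$ have been chosen, and let $Z$ be their union, so $|Z|\leq kD$. Some box $R$ avoids all their traces, and so its cells lie in $G-N[Z]$. If $G-N[Z]$ contains no shortcut for $R$, then merging the cells in blocks of order $b$ gives the required grid. So we may assume that the process yields $k$ shortcuts.

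Each trace comes within distance $b$ of at most $q$ boxes. Hence there are $m$ shortcuts $J_1,\dots,J_m$ such that, for $i\neq j$, the trace of $J_i$ has distance more than $b$ from the box of $J_j$. Their traces contain at most $mq$ points in total. So one of the $mq+1$ outermost concentric rings of width $L\Lambda$ in $S_0$ contains none of these points. Let $S$ be the square formed by this ring and everything inside it, and let $T$ be the set of trace points in $S$.

We group the points of $T$ into clusters, each lying within distance $\lambda$ of a centre in $T$. Start with singletons and $\lambda:=3$. While two centres have distance less than $L\lambda$, merge their clusters, keep one of the two centres, and multiply $\lambda$ by $L+1$. At the end, $\lambda\leq\Lambda$ and the centres are $L\lambda$-dispersed in $S$. Since $2\lambda<b$, the $2m$ feet lie in distinct clusters, and a cluster containing a foot of $J_j$ avoids the trace of every other $J_i$.

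Assign a different shortcut $M_e$ to each edge $e=vv'$ of $H$, and assign the clusters of its feet to $v$ and $v'$. Assign all other clusters to $*$. Apply Lemma~\ref{Routing} to the centres, and let $M_v:=B(A_v)$. By \ref{R2}, the part of the trace of $M_e$ in $S$ lies in $A_v\cup A_{v'}\cup A_*$. So $M_e$ is $2$-far from $M_u$ for every vertex $u\neq v,v'$. This gives a $2$-fat model of $H$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Induced}]
No induced subgraph of $G$ has a $2$-fat $H$ minor. Let $c_0$ and $c_1$ be given by Lemmas~\ref{Closed} and~\ref{Crosses}. If $c$ is large, then Lemma~\ref{Fatten} gives a set $Z$ of bounded size and a $2c_0$-fat grid of order $c_0c_1r$ in $G':=G-N[Z]$ that follows $\B$. Apply Lemma~\ref{Closed} in $G'$ with $d=2$, obtaining a set $Y'$ and a closed grid of order $c_1r$. Lemma~\ref{Crosses} then gives a closed $2$-fat grid $\CC$ of order $r$ with no $2$-cross, and with no $1$-cross if $H$ is a string graph.

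Two subsets of $V(G')$ are $2$-far in $G'$ if and only if they are $2$-far in $G$. Hence $\CC$ is $2$-flat in $G-Y$, where $Y:=N[Z]\cup Y'$. Each ball of $G'$ lies in a ball of $G$ with the same radius, so $Y$ is covered as required.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Degree}]
Korhonen~\cite{Korhonen} proved that, for all $n$ and $\Delta$, every graph with maximum degree at most $\Delta$ and sufficiently large treewidth has the $n\times n$ grid graph as an induced minor. The branch sets form a $2$-fat grid, and each closed neighbourhood meets at most $\Delta+1$ of them. Theorem~\ref{Induced} now gives the first statement, since balls of bounded radius have bounded size.

For the second statement, apply the first with a much larger order. The set $N[Y]$ meets at most $4k(\Delta+1)$ cells. So there is a subsquare of order $d(r+2)$ whose cells avoid $N[Y]$. Cut it into blocks of order $d$, and merge the cells within each of the central $r^2$ blocks. By closedness, a path of length less than $d$ that starts in a cell $C_x$ of a central block ends in a cell $C_y$ with $\|x-y\|<d$. This cell is disjoint from every $C_{x'}$ with $\|x-x'\|>d$. Hence the merged grid is $d$-fat.
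\end{proof}

\end{document}
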